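\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dC}{\mathbb{C}}
\newcommand{\dH}{\mathbb{H}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dT}{\mathbb{T}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bom}{\bm{\omega}}
\DeclareMathOperator{\diam}{Diam}
\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}

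\begin{document}
\title[Periods and limit measures of collapsing K3 surfaces]{Periods and limit measures of K3 surfaces\\ collapsing to an interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the measured Gromov-Hausdorff limits of hyperk\"ahler K3 surfaces which collapse to an interval, and we compute the limit from the periods. The answer is a concave piecewise affine function with integer slopes between $-9$ and $9$. When the limiting period is not a cusp, the slopes are the degrees of the nilmanifold fibers, and curvature concentrates exactly at the corners and the two endpoints.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The aim of this paper is to determine which limits can occur when Ricci-flat K\"ahler metrics on K3 surfaces collapse to an interval, and to read off the limit from cohomological data. Hein, Sun, Viaclovsky and Zhang \cite{HSVZ} constructed families of this kind with Heisenberg nilmanifolds as fibers. We treat arbitrary sequences.

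Throughout, $X$ is the smooth $4$-manifold underlying a K3 surface. Every hyperk\"ahler metric $g$ on $X$ is scaled to have unit diameter, and $\nu_g$ is its volume measure divided by the total volume. As a metric space, a one-dimensional limit is just $[0,1]$, so the information lies in the limit of the measures $\nu_g$. For a continuous function $V:[a,b]\to[0,\infty)$ which is positive on $(a,b)$, we write
\begin{equation}
\bI_V=\big([a,b],\ c\,V\,dz^2,\ c'\,V\,dz\big),
\end{equation}
where $c$ and $c'$ make the diameter and the mass equal to one. This is the space to which a Gibbons-Hawking metric over $\dT^2\times[a,b]$ with potential proportional to $V(z)$ collapses.

\subsection{Earlier work on collapsing hyperk\"ahler K3 surfaces}

\subsubsection{Gluing constructions}
Chen and Chen \cite{CC} glued two asymptotically cylindrical spaces. The result collapses to an interval along $3$-tori, and $V$ is constant. The main theorems of \cite{HSVZ} start from integers $1\le b_\pm\le 9$ and positive integers $w_1,\dots,w_m$ with sum $b_-+b_+$. They give a family collapsing to an interval along nilmanifolds whose degree falls from $b_-$ to $-b_+$ in steps $w_j$, with Tian-Yau bubbles at the ends and Taub-NUT bubbles in between. There $V$ vanishes at both ends, and its slopes are the degrees.

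\subsubsection{Limit spaces}
Sun and Zhang \cite{SZ} proved that every collapsed limit is a flat $\dT^3/\dZ_2$, a singular special K\"ahler $2$-sphere, or the interval. In the first two cases the limit measure is proportional to the Hausdorff measure. Ouyang and Tian \cite{OT} proved the conjecture of Odaka and Oshima \cite{OdOs} that the limit metric space is determined by the limit of the periods in a Satake compactification. This leaves open the measure on the interval.

\subsubsection{Limit measures}
Honda, Sun and Zhang \cite{HSZ} showed that a one-dimensional measured limit is $\bI_V$ for some concave piecewise affine $V$. Oshima and Odaka (see \cite{Od}) attached explicit piecewise affine functions to the points of a $17$-dimensional hyperbolic orbifold; these functions are also implicit in \cite[\S7A]{ABE}. They proved that these functions describe the collapse of the two-dimensional \emph{bases} of elliptic K3 surfaces. A diagonal argument then realizes them along special sequences of K3 metrics. Odaka \cite{Od} conjectured that the same description holds for the K3 metrics themselves along arbitrary sequences, and in particular for Type II degenerations.

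\subsection{Main results}

\begin{definition}\label{d:admissible}
A function $V:[a,b]\to[0,\infty)$, with $a<b$ and $V\not\equiv0$, is \emph{admissible} if
\begin{enumerate}
\item $V$ is continuous, concave and piecewise affine, with slopes in $\{-9,-8,\dots,9\}$;
\item $V(a)=0$ if the slope $9$ occurs, and $V(b)=0$ if the slope $-9$ occurs.
\end{enumerate}
\end{definition}

\begin{theorem}\label{t:classification}
A unit interval with a probability measure is a measured Gromov-Hausdorff limit of hyperk\"ahler metrics on $X$ if and only if it is isomorphic to $\bI_V$ for an admissible function $V$.
\end{theorem}

To say which $V$ occurs, let $\mathcal H^+_g\subset H^2(X,\dR)$ be the positive $3$-plane spanned by the K\"ahler classes of $g$. For $e\in H^2(X,\dR)$ let $|e|_g$ be the length of its orthogonal projection to $\mathcal H^+_g$. An \emph{isotropic plane} is a primitive rank two sublattice $J\subset H^2(X,\dZ)$ on which the intersection form vanishes. On such a plane $|\cdot|_g$ is a Euclidean norm. Let $\Delta(g,J)$ be the covolume of $J$, and let $\epsilon(g,J)$ be its second successive minimum, which is the least $\epsilon$ such that $J$ has a basis of vectors of norm at most $\epsilon$. Given metrics $g_i$, we call a sequence of isotropic planes $J_i$ \emph{short} if $\epsilon(g_i,J_i)\to0$.

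The lattice $J^\perp/J$ is isometric to the even unimodular lattice $\Lambda$ of signature $(1,17)$. The intersection $\mathcal H^+_g\cap J^\perp_\dR$ is a positive line, so it defines a point
\begin{equation}
p(g,J)\in\cP= O(\Lambda)\backslash\dH^{17},
\end{equation}
where $\dH^{17}$ is the space of positive lines in $\Lambda_\dR$. We write $p_i\to\infty$ if $p_i$ leaves every compact subset of $\cP$. Formula \eqref{e:V} below assigns an admissible function $V_p$ to each $p\in\cP$, up to translation, reflection and the scaling $V(z)\mapsto\lambda V(z/\lambda)$.

\begin{theorem}\label{t:periods}
Let $g_i$ be a sequence of hyperk\"ahler metrics on $X$.
\begin{enumerate}
\item If $J_i$ is short and $p(g_i,J_i)\to p\in\cP$, then
\begin{equation}
(X,g_i,\nu_{g_i})\xrightarrow{mGH}\bI_{V_p}.
\end{equation}
\item If $(X,g_i)$ converges to the unit interval, then a short sequence $J_i$ exists. If moreover $p(g_i,J_i)\to\infty$ for some short sequence, then the limit measure is the Lebesgue measure.
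\end{enumerate}
\end{theorem}

The next theorem extends the description of the regular regions and the domain wall crossing theorem of \cite{HSVZ} to all sequences as in Theorem \ref{t:periods}(1). We normalize $|\Rm|$ so that $\int_X|\Rm|^2\dvol=8\pi^2\chi(X)$.

\begin{theorem}\label{t:walls}
In the situation of Theorem \ref{t:periods}(1), write $V=V_p:[a,b]\to[0,\infty)$, and let $\cS_V$ consist of $a$, $b$ and the corners of $V$. After passing to a subsequence, the following hold.
\begin{enumerate}
\item (Regular regions) Over each compact interval in $[a,b]\setminus\cS_V$ the curvature of $g_i$ is uniformly bounded, and the collapse is along a fibration. For fixed $z$ and large $i$, the fiber over $z$ is a circle bundle over $\dT^2$ with Euler number $\pm V'(z)$. Its diameter is comparable to $\epsilon(g_i,J_i)$, and its circles have length comparable to $\Delta(g_i,J_i)$. The volume of $g_i$ is comparable to $\Delta(g_i,J_i)^2$.
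\item (Singular points) As measures on $[a,b]$,
\begin{equation}\label{e:energy}
\frac{1}{8\pi^2}|\Rm_{g_i}|^2\dvol_{g_i}\ \rightharpoonup\ \big(12-V'(a)\big)\delta_a-V''|_{(a,b)}+\big(12+V'(b)\big)\delta_b.
\end{equation}
In particular the curvature blows up at every point of $\cS_V$.
\end{enumerate}
Every admissible function $V$ occurs for some such sequence.
\end{theorem}

\begin{corollary}\label{c:typeII}
Let $(X_\tau,L_\tau)$, $0<|\tau|<1$, be a holomorphic family of smooth polarized K3 surfaces whose monodromy $T$ satisfies $T\ne1$ and $(T-1)^2=0$. Let $J$ be the saturation of the image of $T-1$, and let $p\in\cP$ be the point defined by $c_1(L_\tau)\in J^\perp/J$. As $\tau\to0$, the Ricci-flat metrics in $c_1(L_\tau)$, scaled to unit diameter, converge to $\bI_{V_p}$ in the measured Gromov-Hausdorff sense, and Theorem \ref{t:walls} applies to them.
\end{corollary}

\begin{remark}
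Compared with the main theorem of \cite{HSVZ}, the walls may be placed anywhere, $V$ need not vanish at the ends, and the degrees need not change sign. For example, $V(z)=9z$ on $[0,1]$ gives a collapse with fibers of degree $9$, no interior wall, and masses $3$ and $21$ in \eqref{e:energy}. On the other hand, we compute the energy at each singular point but do not identify the bubbles there, which \cite{HSVZ} does for its families.
\end{remark}

\begin{remark}
The family of functions $V_p$ is due to Oshima and Odaka; we give our own coordinates for it and use no result of \cite{Od}. What is new is that these functions govern every one-dimensional collapse, as predicted in \cite{Od}. Together with \cite{SZ,OT}, which cover limits of dimension at least two, Theorem \ref{t:periods} computes all measured limits of hyperk\"ahler K3 surfaces from their periods.
\end{remark}

\subsection{Cutting along nilmanifolds}

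The difficulty is that an arbitrary sequence may form a complicated tree of bubbles at each singular point. We never enter these regions. Near a regular fiber, one of the K\"ahler forms can be made invariant under a Hamiltonian circle action without changing its class. Symplectic cutting then turns $X$ into a chain of closed symplectic $4$-manifolds with anticanonical tori. The classification of symplectic $4$-manifolds with $c_1\cdot[\omega]>0$ shows that the two ends are rational and the other pieces are ruled over a torus, as in a Type II Kulikov degeneration. The areas of the tori can then be computed in two ways. Cohomologically they are values of $V_p$, and metrically they are determined by the limit density.

Capping off a nilmanifold by a symplectic torus is an idea that Ohta and Ono \cite{OO2} used for fillings of simple elliptic singularities. Our model for $J^\perp/J$ is the one from Friedman's study of Type II degenerations \cite{Fr}. Extracting periods from collapsing tori was proposed in \cite[\S7.2]{SZ}, and carried out in \cite{OT} for limits of dimension two and three.

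\subsection{Outline of the paper}

Section \ref{s:model} defines the functions $V_p$. Section \ref{s:cuts} contains the symplectic topology. Section \ref{s:regular} produces the circle actions and compares the two computations of area. Section \ref{s:proofs} proves the main theorems. The construction of \cite{HSVZ} enters there as the starting point of a connectedness argument.

\section{The model densities}\label{s:model}

\subsection{The lattice and its fundamental chamber}

Let $M$ be the lattice with orthogonal basis $H_-,H_+,E_1,\dots,E_{18}$, where $H_\pm^2=1$ and $E_l^2=-1$. The vector
\begin{equation}
\xi=3H_--3H_+-E_1-\dots-E_{18}
\end{equation}
is primitive, isotropic and characteristic. Hence $\xi^\perp/\dZ\xi$ is even and unimodular of signature $(1,17)$, and we take it as our model of $\Lambda$. It contains the $19$ roots
\begin{equation}\label{e:roots}
E_l-E_{l+1}\quad(1\le l\le17),\qquad H_--E_1-E_2-E_3,\qquad H_++E_{16}+E_{17}+E_{18}.
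\end{equation}
Their diagram is a chain of $17$ vertices, with one more vertex attached to the third and one to the fifteenth.

\begin{theorem}[{Vinberg \cite{Vi}; see \cite[Chapter 27]{CS}}]\label{t:vinberg}
The even unimodular lattice of signature $(1,17)$ is generated by $19$ roots with this diagram. The vectors of positive square which pair nonnegatively with these roots form a strict fundamental domain for the reflection group $\mathcal W$ on one component of the positive cone. The isometry group of the lattice is $\{\pm1\}\times(\mathcal W\rtimes\dZ_2)$, where $\dZ_2$ is the symmetry of the diagram.
\end{theorem}

The roots \eqref{e:roots} have the same Gram matrix as these. They therefore generate a unimodular sublattice of full rank, which must be $\Lambda$, and the theorem applies to them.

A \emph{configuration} is a real tuple $\bz=(z_-,z_1,\dots,z_{18},z_+)$ with $\sum_l z_l=9(z_-+z_+)$. Define $v_\bz\in M_\dR$ by
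\begin{equation}\label{e:vz}
v_\bz\cdot H_-=-3z_-,\qquad v_\bz\cdot E_l=-z_l,\qquad v_\bz\cdot H_+=3z_+.
\end{equation}
The linear relation says that $v_\bz\cdot\xi=0$. Translating all entries of $\bz$ adds a multiple of $\xi$ to $v_\bz$, so configurations modulo translation form $\Lambda_\dR$. Put
\[
y_-=3z_--z_1-z_2,\qquad y_+=3z_+-z_{17}-z_{18}.
\]
We call $\bz$ \emph{reduced} if $v_\bz$ lies in the fundamental domain, that is,
\begin{equation}\label{e:reduced}
v_\bz^2>0,\qquad z_1\le\dots\le z_{18},\qquad y_-\le z_3,\qquad z_{16}\le y_+.
\end{equation}
We call it \emph{normalized} if $v_\bz^2=2$. The symmetry of the diagram is induced by $H_-\leftrightarrow H_+$, $E_l\mapsto-E_{19-l}$, and it sends $\bz$ to $\bz^*=(-z_+,-z_{18},\dots,-z_1,-z_-)$. Thus each $p\in\cP$ is represented by a normalized reduced configuration, which is unique up to translation and $\bz\mapsto\bz^*$.

\subsection{The functions $V_p$}

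Write $x_+=\max\{x,0\}$ for an expression $x$ in parentheses. For a reduced configuration set
\begin{gather}
a=\max\{z_-,\tfrac12(3z_--z_1)\},\qquad b=\min\{z_+,\tfrac12(3z_+-z_{18})\},\\
Q_\bz(z)=9(z-z_-)^2-\sum_{l=1}^{18}(z-z_l)_+^2+(y_--z)_+^2-(z-y_+)_+^2,\label{e:Q}\\
V_\bz(z)=\tfrac12Q_\bz'(z)=9(z-z_-)-\sum_{l=1}^{18}(z-z_l)_+-(y_--z)_+-(z-y_+)_+.\label{e:V}
\end{gather}
If $\bz$ represents $p$, we define $V_p$ to be the restriction of $V_\bz$ to $[a,b]$.

\begin{lemma}\label{l:admissible}
For reduced $\bz$ we have $Q_\bz(a)=0$ and $Q_\bz(b)=v_\bz^2$, and $V_\bz|_{[a,b]}$ is admissible. Every admissible function arises in this way.
\end{lemma}

\begin{proof}
By \eqref{e:reduced} we have $a\le z_3\le z_{16}\le b$ and $a\le y_+$. There are two cases at the left end.

If $z_1\ge z_-$, then $a=z_-$ and $y_-\le a$. So $Q_\bz(a)=V_\bz(a)=0$, and the slope to the right of $a$ is at most $9$.

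If $z_1<z_-$, then $a>z_1$, $3(a-z_-)=a-z_1$ and $y_--a=a-z_2$. Substitution gives
\begin{equation}\label{e:Va}
Q_\bz(a)=0,\qquad V_\bz(a)=2\big(\min\{a,z_2\}-z_1\big)\ge0.
\end{equation}
Since $y_->a$ only if $z_2<a$, the slope to the right of $a$ is at most $8$.

For every $z$ we have $v_\bz^2=(v_\bz+z\xi)^2=9(z-z_-)^2+9(z_+-z)^2-\sum_l(z-z_l)^2$. It follows that $v_\bz^2-Q_\bz(z)=Q_{\bz^*}(-z)$ and $V_\bz(z)=V_{\bz^*}(-z)$, which gives the corresponding statements at $b$. The function $V_\bz$ is concave with integer slopes, and $2\int_a^bV_\bz=v_\bz^2>0$. So it is admissible on $[a,b]$.

Conversely, let $V:[a,b]\to[0,\infty)$ be admissible. List $a$ with multiplicity $9-V'(a)$, each corner with multiplicity the drop in slope, and $b$ with multiplicity $9+V'(b)$. This gives $z_1\le\dots\le z_{18}$. If $V(a)>0$, then $z_1=a$ by admissibility, and we move $z_1$ to $a-V(a)/2$. If $V(b)>0$, we likewise move $z_{18}$ to $b+V(b)/2$. Put $z_-=a-V(a)/6$ and $z_+=b+V(b)/6$. Comparing slopes and one endpoint value, we find that on $[a,b]$
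\[
9(z-z_-)-\sum_l(z-z_l)_+=V(z)=9(z_+-z)-\sum_l(z_l-z)_+.
\]
The equality of the outer terms is the relation $\sum_l z_l=9(z_-+z_+)$. Also $y_-\le a$ and $y_+\ge b$, and the endpoints attached to $\bz$ are $a$ and $b$. Hence $V_\bz=V$ on $[a,b]$. The computation above gives $v_\bz^2=2\int_a^bV>0$, so $\bz$ is reduced.
\end{proof}

For normalized $\bz$ we use the volume coordinate $s=\int_a^zV_\bz=Q_\bz(z)/2\in[0,1]$, and define
\begin{equation}
W_\bz(s)=V_\bz(z)^2,\qquad\text{so that}\qquad W_\bz'(s)=2V_\bz'(z).
\end{equation}
Thus $W_\bz$ is concave and $18$-Lipschitz, and $W_{\bz^*}(s)=W_\bz(1-s)$. On $\bI_V$ the density of the measure with respect to arclength is proportional to $V^{1/2}$. Hence a space $([0,1],dt^2,\rho\,dt)$ of unit mass is isomorphic to $\bI_{V_\bz}$ provided that
\begin{equation}\label{e:criterion}
W_\bz(s(t))=c\,\rho(t)^4\ \text{ for some }c>0,\qquad\text{where }s(t)=\int_0^t\rho.
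\end{equation}

\begin{lemma}\label{l:limits}
Let $\bz_i$ be normalized reduced configurations representing $p_i\in\cP$.
\begin{enumerate}
\item If $p_i\to p\in\cP$, then a subsequence of $W_{\bz_i}$ converges uniformly to $W_\bz$, where $\bz$ is a normalized reduced configuration representing $p$.
\item If $p_i\to\infty$, then $W_{\bz_i}(s)/W_{\bz_i}(s')\to1$ uniformly for $s,s'$ in compact subsets of $(0,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Translate so that $a_i=0$, and write $W_i=W_{\bz_i}$. The space $\cP$ is the quotient of the fundamental polyhedron by an involution. So in case (1) a subsequence of $\bz_i$ converges. The claim follows because \eqref{e:Q} and \eqref{e:V} are continuous in $\bz$ and the $W_i$ are uniformly Lipschitz.

For (2), suppose that along a subsequence some ratios of values of $W_i$ on $[\delta,1-\delta]$ stay away from $1$. By the Lipschitz bound, the $W_i$ are then uniformly bounded. Each $W_i$ has a slope of absolute value at least $2$ somewhere in $[\delta,1-\delta]$. Concavity gives $\max W_i\ge2\delta$, and then $W_i(s)\ge2\delta\min\{s,1-s\}$. Therefore $b_i=\int_0^1W_i^{-1/2}ds$ is bounded, and so are the endpoint values of $V_{\bz_i}$.

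These quantities bound the configuration. Indeed $z_3,\dots,z_{16}\in[a,b]$. If $z_1\ge z_-$, then also $z_-,z_1,z_2\in[a,b]$. If $z_1<z_-$, then $z_2$ and $y_-$ are at most $b$ and have sum $2a$, which bounds $z_2$. Then \eqref{e:Va} bounds $z_1$, and $3z_-=2a+z_1$. The right end is symmetric. So the $v_{\bz_i}$ are bounded vectors of square $2$, contradicting $p_i\to\infty$.
\end{proof}

\section{Symplectic cuts of the K3 surface}\label{s:cuts}

We identify $H_2$ with $H^2$ on closed oriented $4$-manifolds, and write $\omega(x)$ for $[\omega]\cdot x$. Circle actions have period one.

\begin{definition}\label{d:cutting}
A \emph{cutting system} consists of a symplectic form $\omega$ on $X$ and disjoint closed connected hypersurfaces $N_1,\dots,N_m$, $m\ge1$. These divide $X$ into compact connected pieces $X_0,\dots,X_m$ with $X_{j-1}\cap X_j=N_j$, and we require the following.
\begin{enumerate}
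\item Near each $N_j$ there is a free Hamiltonian circle action, $N_j$ is a level set of its moment map, and $D_j=N_j/S^1$ is a $2$-torus.
\item There are a compatible almost complex structure on $X$ and a trivialization of its canonical bundle, both invariant near the $N_j$.
\end{enumerate}
The \emph{rim lattice} $R_j\subset H_2(X,\dZ)$ is generated by the preimages in $N_j$ of loops in $D_j$.
\end{definition}

Rim tori are Lagrangian and can be pushed off $N_j$. So $R_j$ is isotropic and orthogonal to $[\omega]$.

Collapsing the orbits in the boundary of $X_j$ gives Lerman's symplectic cut \cite{Le}, a closed symplectic manifold $(Y_j,\omega_j)$. The reduced space $D_j$ is a symplectic torus in both $Y_{j-1}$ and $Y_j$, with opposite normal bundles. Let $k_j$ be its self-intersection in $Y_{j-1}$. Up to sign, $k_j$ is the Euler number of $N_j\to D_j$. Put $X_{<j}=X_0\cup\dots\cup X_{j-1}$. The main result of this section is the following.

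\begin{proposition}\label{p:cut}
For any cutting system, the lattices $R_j$ are all equal to one isotropic plane $J$, and $\chi(X_{<j})=12-k_j$. There are a reduced configuration $\bz$, an isometry $\Lambda\to J^\perp/J$ taking $v_\bz$ to $[\omega]$, and points $a<\zeta_1<\dots<\zeta_m<b$ at which $V_\bz$ is differentiable, such that
\begin{equation}\label{e:cut}
Q_\bz(\zeta_j)=\int_{X_{<j}}\omega^2,\qquad V_\bz(\zeta_j)=\omega_j(D_j),\qquad V_\bz'(\zeta_j)=k_j.
\end{equation}
\end{proposition}

We need two known results. Part (1) below is due to Liu \cite{Liu} and Ohta-Ono \cite{OO1}, building on McDuff \cite{Mc}. For (2) see \cite[Section 1 and Proposition 2.1]{KK}.

\begin{theorem}\label{t:symplectic}
Let $(Y,\omega)$ be a closed connected symplectic $4$-manifold with $c_1\cdot[\omega]>0$.
\begin{enumerate}
\item Either $Y$ is \emph{rational}, meaning $S^2\times S^2$ with a product form or a symplectic blow-up of $\dC P^2$ at $n\ge0$ points, or $Y$ is a symplectic blow-up of an $S^2$-bundle with symplectic fibers over a surface of genus $h\ge1$. In the last case, if $C$ is the fiber class and $E$ is the class of one of the blow-ups, then $E$ and $C-E$ are represented by symplectic spheres.
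\item If $Y$ is a blow-up of $\dC P^2$, then $H_2(Y,\dZ)$ has a \emph{reduced basis}. This is an orthogonal basis $H,E_1,\dots,E_n$ with $H^2=1$, $E_l^2=-1$ and $c_1=3H-\sum E_l$, such that
\[
\omega(E_1)\ge\dots\ge\omega(E_n)>0,\qquad \omega(H)>\sum_{l\le\min\{n,2\}}\omega(E_l),\qquad \omega(H)\ge\sum_{l\le\min\{n,3\}}\omega(E_l).
\]
\end{enumerate}
\end{theorem}

\subsection{The pieces}

\begin{lemma}\label{l:pieces}
The manifolds $Y_0$ and $Y_m$ are rational, with first Chern classes $D_1$ and $D_m$, and $\chi(X_{<j})=12-k_j$. For $0<j<m$, the manifold $Y_j$ is an $S^2$-bundle over a torus blown up at $k_j-k_{j+1}$ points, and the inclusions of $D_j$ and $D_{j+1}$ are isomorphisms on $H_1$. If $C_j$ is its fiber class, the exceptional classes $E_{j,l}$ can be chosen so that
\begin{equation}\label{e:middle}
\begin{gathered}
C_j\cdot D_j=C_j\cdot D_{j+1}=E_{j,l}\cdot D_{j+1}=1,\qquad E_{j,l}\cdot D_j=0,\\
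D_{j+1}=D_j+k_jC_j-\sum_lE_{j,l},\qquad 0<\omega_j(E_{j,l})<\omega_j(C_j).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Let $Y$ be the cut of a union of consecutive pieces other than $X$ itself. We first show that $c_1(Y)$ is the sum of its one or two boundary tori. Invariant compatible almost complex structures form a contractible space. So we may deform the structure in Definition \ref{d:cutting}(2), carrying the invariant trivialization along, until it extends smoothly over the tori. Near such a torus $D$, the generator $K$ of the action rotates the normal discs. Let $w$ be an invariant extension of a nowhere vanishing vector field tangent to $D$. Then $K\wedge w$ is an invariant section of $\Lambda^2_\dC TY$ with a simple positive zero along $D$. Its ratio to the trivializing section is an invariant $\dC^*$-valued function, which does not wind around $D$. This proves the claim. In particular $c_1(Y)$ has positive area, and Theorem \ref{t:symplectic} applies to $Y$.

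Now let $Y$ be the cut of $X_{<j}$. By excision,
\[
H_1(Y,D_j)\cong H_1(X,X_j\cup\dots\cup X_m)=0,
\]
since $X$ is simply connected. So $H_1(D_j)\to H_1(Y)$ is onto. If $Y$ were ruled with $h\ge1$, this would force $h=1$, and $D_j$ would map to the base with degree $\pm1$. But that degree is $D_j\cdot C=c_1\cdot C=2$. Hence $Y$ is rational, and $\chi(X_{<j})=\chi(Y)=12-c_1^2=12-k_j$. The same argument applies on the other side of $N_j$.

For $0<j<m$ we obtain $\chi(Y_j)=k_j-k_{j+1}$ and $c_1(Y_j)^2=(D_j+D_{j+1})^2=k_{j+1}-k_j$. Since $c_1^2+\chi=12(1-h)$, with $h=0$ in the rational case, we have $h=1$. The number of blow-ups is then $r=k_j-k_{j+1}$. If $Y'$ is the cut of $X_{<j+1}$, which is simply connected, then $H_1(Y_j,D_j)\cong H_1(Y',X_{<j})=0$. So $H_1(D_j)\to H_1(Y_j)\cong\dZ^2$ is an isomorphism, and the same holds for $D_{j+1}$ by symmetry. Thus $C_j\cdot D_j$ and $C_j\cdot D_{j+1}$ are $\pm1$. Their sum is $2$, so both equal $1$.

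The class $D_{j+1}-D_j$ is orthogonal to $C_j$, so it has the form $nC_j-\sum_lc_lE_{j,l}$. Each $c_l$ is odd, because $(D_j+D_{j+1})\cdot E_{j,l}=1$. Squaring gives $\sum c_l^2=r$, so $c_l=\pm1$. When $c_l=-1$ we replace $E_{j,l}$ by $C_j-E_{j,l}$. Then $E_{j,l}\cdot D_j=0$, and pairing with $D_j$ gives $n=k_j$. The inequalities follow from Theorem \ref{t:symplectic}(1).
\end{proof}

The classes $D_j,C_j,E_{j,l}$ form a basis of $H_2(Y_j,\dZ)$. Write $f=\omega_j(C_j)$. Inverting the intersection matrix and using \eqref{e:middle}, we get
\begin{equation}\label{e:step}
\begin{split}
\omega_j(D_{j+1})&=\omega_j(D_j)+k_jf-\sum_l\omega_j(E_{j,l}),\\
\int_{X_j}\omega^2&=2f\,\omega_j(D_j)+k_jf^2-\sum_l\omega_j(E_{j,l})^2.
\end{split}
\end{equation}

\subsection{The cohomology of the chain}

Let $\Xi\subset\bigoplus_jH_2(Y_j,\dZ)$ be the sublattice of tuples $(x_0,\dots,x_m)$ with $x_{j-1}\cdot D_j=x_j\cdot D_j$ for $1\le j\le m$.

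\begin{lemma}\label{l:chain}
The lattices $R_j$ are all equal to one isotropic plane $J$. There is a homomorphism $\Psi:\Xi\to J^\perp/J$ which preserves intersection numbers and satisfies $\omega(\Psi(x))=\sum_j\omega_j(x_j)$.
\end{lemma}

\begin{proof}
First cut along $N_1$ alone. Both cuts are simply connected, so the first homology of each side of $N_1$ is generated by the orbit class. On a side where $D_1^2\le0$ this class vanishes, because the cut then has an exceptional class, whose intersection number with $D_1$ is one. Hence every $u\in H_1(D_1)$ lifts to a class in $H_1(N_1)$ which vanishes on both sides. This lift is the Mayer-Vietoris boundary of a class in $H_2(X)$, whose intersection with the rim torus over $u'$ is $\pm u\cdot u'$. It follows that $R_1$ has rank two and that $H_2(X)\to\operatorname{Hom}(R_1,\dZ)$ is onto. So $J=R_1$ is primitive.

Let $Z$ be the union of the $Y_j$ along the $D_j$, and let $c:X\to Z$ collapse the orbits in the $N_j$. The Mayer-Vietoris sequence reads
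\[
\bigoplus_jH^1(Y_j)\longrightarrow\bigoplus_jH^1(D_j)\xrightarrow{\ \delta\ }H^2(Z)\longrightarrow\Xi\longrightarrow0.
\]
By naturality, $c^*\delta H^1(D_j)=R_j$. For $0<j<m$ the group $H^1(Y_j)$ restricts isomorphically to both $D_j$ and $D_{j+1}$, so exactness gives $R_j=R_{j+1}$. Since $c_*[X]=\sum_j[Y_j]$, we have $c^*x\cdot c^*x'=\sum_jx_j\cdot x_j'$. Hence $c^*$ takes values in $J^\perp$ and induces a map $\Psi$ which preserves intersection numbers.

Finally, represent the $x_j$ by closed forms which near each torus are pulled back from a form on that torus, the same form on both sides. They glue to a closed form on $X$ which represents $\Psi(x)$ modulo $J_\dR$. Integrating its wedge product with $\omega$ over each piece gives the last assertion.
\end{proof}

\subsection{Proof of Proposition \ref{p:cut}}

\noindent\textbf{Step 1.} We reduce to a lattice of rank $20$. Put
\[
M'=H_2(Y_0)\oplus\bigoplus_{j,l}\dZ E_{j,l}\oplus H_2(Y_m),\qquad \xi'=\Big(D_1,\,-\sum_{j,l}E_{j,l},\,-D_m\Big).
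\]
The rank is $(10-k_1)+(k_1-k_m)+(10+k_m)=20$. Write $x\in M'$ as $(x_0,e_1,\dots,e_{m-1},x_m)$, with $e_j$ in the span of the $E_{j,l}$. Define
\[
n_1=x_0\cdot D_1,\qquad n_{j+1}=n_j+e_j\cdot D_{j+1},\qquad x_j=e_j+n_jC_j\qquad(0<j<m).
\]
By \eqref{e:middle} we have $x_j\cdot D_j=n_j$, $x_j\cdot D_{j+1}=n_{j+1}$ and $x_j^2=e_j^2$. Also $x\cdot\xi'=n_m-x_m\cdot D_m$. So $x\mapsto(x_0,\dots,x_m)$ maps $\xi'^\perp$ to $\Xi$. Composing with $\Psi$ gives a map $\Psi':\xi'^\perp\to J^\perp/J$ which preserves intersection numbers.

Choose $\zeta_1\in\dR$ and put $\zeta_{j+1}=\zeta_j+\omega_j(C_j)$. Define $v\in M'_\dR$ by its pairings with the summands:
\begin{gather*}
v\cdot x_0=\omega_0(x_0)-\zeta_1\,x_0\cdot\xi',\qquad v\cdot e_j=\omega_j(e_j)-\zeta_{j+1}\,e_j\cdot\xi',\\
v\cdot x_m=\omega_m(x_m)-\zeta_m\,x_m\cdot\xi'.
\end{gather*}
For $x\in\xi'^\perp$, the terms containing the $\zeta_j$ add up to
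\[
-\zeta_1n_1-\sum_{j=1}^{m-1}\zeta_{j+1}(n_{j+1}-n_j)+\zeta_mn_m=\sum_{j=1}^{m-1}n_j\,\omega_j(C_j).
\]
Therefore
\begin{equation}\label{e:pairing}
v\cdot x=\omega(\Psi'(x))\qquad\text{for all }x\in\xi'^\perp.
\end{equation}

\noindent\textbf{Step 2.} We identify $(M',\xi')$ with $(M,\xi)$. Choose a reduced basis for each end which is a blow-up of $\dC P^2$. The \emph{exceptional vectors} of $M'$ are the exceptional basis classes of $Y_0$, the $E_{j,l}$, and the negatives of the exceptional basis classes of $Y_m$. An end equal to $S^2\times S^2$ contributes none. There are at least $16$ exceptional vectors, and each satisfies $E^2=-1$ and $E\cdot\xi'=1$. Call $-v\cdot E$ the \emph{position} of $E$. For the three kinds of vectors the positions are
\[
\zeta_1-\omega_0(E)<\zeta_1,\qquad z_{j,l}=\zeta_{j+1}-\omega_j(E_{j,l})\in(\zeta_j,\zeta_{j+1}),\qquad \zeta_m+\omega_m(-E)>\zeta_m.
\]

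If $Y_0$ is a blow-up of $\dC P^2$, let $H_-$ be the class $H$ of its basis. If $Y_0=S^2\times S^2$, let $C',C''$ be the rulings, with $\omega_0(C')\ge\omega_0(C'')$, and let $L$ be an exceptional vector of least position. We then replace $C',C'',L$ by the orthogonal vectors
\begin{equation}\label{e:quadric}
H_-=C'+C''-L,\qquad E'=C'-L,\qquad E''=C''-L,
\end{equation}
and count $E',E''$ as exceptional vectors in place of $L$. Note that $3H_--E'-E''=D_1-L$ and $H_--E'-E''=L$.

At the right end we define $H_+$ in the same way. If $Y_m=S^2\times S^2$, we take $L$ of greatest position, put $H_+=C'+C''+L$, and use $-C'-L$ and $-C''-L$ as the new exceptional vectors.

There are now $18$ exceptional vectors. Number them $E_1,\dots,E_{18}$ by increasing position. Then $\xi'=3H_--3H_+-\sum E_l$, which gives the identification. A complement of $\dZ\xi$ in $\xi^\perp$ is unimodular of rank $18$, so $\Psi'$ maps it isomorphically onto $J^\perp/J$. Then $\Psi'(\xi)$ is orthogonal to everything and vanishes. Thus $\Psi'$ induces an isometry $\Lambda\to J^\perp/J$. By \eqref{e:pairing}, $v\cdot\xi=0$ and $v$ is mapped to $[\omega]$. So $v=v_\bz$ for a configuration $\bz$ with $v_\bz^2>0$, whose entries $z_l$ are the positions.

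\medskip
\noindent\textbf{Step 3.} We check that $\bz$ is reduced and that $a<\zeta_1$ and $\zeta_m<b$. By symmetry it is enough to treat the left end.

Suppose $Y_0$ is a blow-up of $\dC P^2$ at $n$ points. For $l\le3$, the number $d_l=\zeta_1-z_l$ equals $\omega_0(E_l)$ if $l\le n$, and is negative otherwise. We have
\[
3(\zeta_1-z_-)=\omega_0(H_-),\quad 2\zeta_1-(3z_--z_1)=\omega_0(H_-)-d_1,\quad \zeta_1-y_-=\omega_0(H_-)-d_1-d_2.
\]
The inequalities for a reduced basis now give $a<\zeta_1$, $y_-<\zeta_1$ and $y_-\le z_3$.

Suppose $Y_0=S^2\times S^2$, and let $y>\zeta_1$ be the position of $L$. The positions of $E'$ and $E''$ are
\[
z_1=2\zeta_1-y-\omega_0(C'),\qquad z_2=2\zeta_1-y-\omega_0(C'')<\zeta_1.
\]
Moreover $y_-=y\le z_3$, by the choice of $L$. Since $z_2+y<2\zeta_1$, both $\frac12(3z_--z_1)=\frac12(z_2+y)$ and $z_-=\frac13(z_1+z_2+y)$ are less than $\zeta_1$.

\medskip
\noindent\textbf{Step 4.} We claim that on a neighborhood of $[\zeta_1,\zeta_m]$,
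\begin{equation}\label{e:Qcut}
Q_\bz(z)=\big([\omega_0]+(z-\zeta_1)D_1\big)^2-\sum_{j,l}(z-z_{j,l})_+^2.
\end{equation}
The class $[\omega_0]+(z-\zeta_1)D_1$ is the component of $v+z\xi$ in $H_2(Y_0,\dR)$. If both ends are blow-ups of $\dC P^2$, then $y_-<\zeta_1$ and $y_+>\zeta_m$, and \eqref{e:Qcut} is just \eqref{e:Q}. If $Y_m=S^2\times S^2$, then $E_{17}$ and $E_{18}$ contribute nothing to \eqref{e:Q}, and the term $-(z-y_+)_+^2$ restores the contribution of the vector that they replaced. If $Y_0=S^2\times S^2$, then \eqref{e:quadric} gives
\[
9(z-z_-)^2-(z-z_1)^2-(z-z_2)^2=\big([\omega_0]+(z-\zeta_1)D_1\big)^2-(z-y_-)^2.
\]
Adding $(y_--z)_+^2$ turns the last term into $-(z-y_-)_+^2$, which is again the contribution of the replaced vector. This proves \eqref{e:Qcut}.

Evaluating \eqref{e:Qcut} and its first two derivatives at $\zeta_1$ gives \eqref{e:cut} for $j=1$. The other cases follow by induction from \eqref{e:step}, since $\zeta_{j+1}-\zeta_j=\omega_j(C_j)$ and $\zeta_{j+1}-z_{j,l}=\omega_j(E_{j,l})$. \qed

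\section{Geometry of the regular collapsing regions}\label{s:regular}

In this section $(X,g_i,\nu_{g_i})$ converges to $([0,1],dt^2,\nu)$. By \cite[Theorem 1.1]{HSZ}, $\nu=\rho\,dt$ with $\rho$ continuous and positive on $(0,1)$. We put $s(t)=\int_0^t\rho$ and $\Vol_i=\Vol(X,g_i)$. Let $\bom_i$ be a hyperk\"ahler triple for $g_i$, so each of its three forms has square $2\dvol_{g_i}$. The notation $\asymp$ means that the ratio is bounded above and below independently of $i$.

\subsection{The regular fibration}

Cheeger and Tian \cite[Theorem 0.8]{CT} proved that there are constants $\epsilon_0,C>0$ such that on a complete Ricci-flat $4$-manifold,
\begin{equation}\label{e:CT}
\int_{B_r(x)}|\Rm|^2\dvol\le\epsilon_0\quad\Longrightarrow\quad\sup_{B_{r/2}(x)}|\Rm|\le Cr^{-2}.
\end{equation}
The total energy of $g_i$ is fixed. So we may pass to a subsequence and fix a finite set $\cS\subset[0,1]$, containing $0$ and $1$, away from which the curvature is locally uniformly bounded. Points and compact intervals in $[0,1]\setminus\cS$ are called \emph{regular}. We use the following form of the Cheeger-Fukaya-Gromov theory \cite{CFG}.

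\begin{theorem}[{\cite[Theorem 3.25, Proposition 3.26, Corollary 3.30]{SZ}}]\label{t:fibration}
Let $I$ be a regular interval. For large $i$ there are a domain $U_i\subset X$ and a fiber bundle $F_i:U_i\to I$ which realizes the Gromov-Hausdorff approximation over $I$, with the following properties.
\begin{enumerate}
\item The fibers have diameter $o(1)$, and $|dF_i|=1+o(1)$, $|\nabla^2F_i|\le C$.
\item $U_i\cong I\times(\Gamma_i\backslash G_i)$ over $I$, where $G_i$ is $\dR^3$ or the Heisenberg group and $\Gamma_i\subset G_i$ is a lattice.
\item There is a triple $\bom_i^\dagger$ of closed $2$-forms on $U_i$ whose lift to $I\times G_i$ is left-invariant, and $|\nabla^k(\bom_i^\dagger-\bom_i)|=o(1)$ for each $k\ge0$.
\end{enumerate}
\end{theorem}

The triple $\bom_i^\dagger$ is definite, so it determines an invariant metric $g_i^\dagger$, which is $o(1)$-close to $g_i$ in every $C^k$. By (1), the logarithm of the volume of $F_i^{-1}(t)$ is uniformly Lipschitz in $t$. The coarea formula therefore gives, for $t$ in the interior of $I$,
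\begin{equation}\label{e:density}
\Vol(F_i^{-1}(t))=(1+o(1))\,\rho(t)\Vol_i.
\end{equation}

We choose a primitive central element of $\Gamma_i$ as follows. In the Heisenberg case we take a generator of the center. In the abelian case we take a shortest nonzero element for $g_i^\dagger$ on the fiber over the midpoint of $I$. This element generates a free circle action on $U_i$ which preserves $F_i$, $\bom_i^\dagger$ and $g_i^\dagger$. Let $K$ be its generator. On $F_i^{-1}(t)$ the orbits have a constant length $\ell_i(t)$, and the quotient is a flat torus $T_i(t)$ of area $A_i(t)$. By \eqref{e:density},
\begin{equation}\label{e:lA}
\ell_i(t)A_i(t)=(1+o(1))\,\rho(t)\Vol_i.
\end{equation}
Let $R_i^I\subset H_2(X,\dZ)$ be the isotropic lattice generated by the preimages of loops in $T_i(t)$, and let $J_i^I$ be its saturation.

\begin{lemma}\label{l:short}
Let $e\in R_i^I$ be the class of the preimage of a closed geodesic $\gamma\subset T_i(t)$. Then, uniformly in $\gamma$,
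\begin{equation}\label{e:homothety}
|e|_{g_i}=(1+o(1))\,\frac{\ell_i(t)\operatorname{length}(\gamma)}{\sqrt{2\Vol_i}}.
\end{equation}
In particular $R_i^I$ has rank two. Moreover $\sup_I\ell_i\to0$, and the sequence $J_i^I$ is short.
\end{lemma}

\begin{proof}
The preimage of $\gamma$ is tangent to two left-invariant vector fields. So the three forms of $\bom_i^\dagger$ restrict to constant multiples $c_\alpha$ of its area form. A hyperk\"ahler triple satisfies $\sum_\alpha\omega_\alpha(u,u')^2=1$ for orthonormal $u,u'$, hence $\sum c_\alpha^2=1+o(1)$. The periods of $\bom_i$ over $e$ are thus $(c_\alpha+o(1))\,\ell_i(t)\operatorname{length}(\gamma)$, which gives \eqref{e:homothety}.

Now work at the midpoint of $I$. Let $\lambda_1\le\lambda_2$ be the successive minima of the lattice of $T_i$. Then $A_i\asymp\lambda_1\lambda_2$ and $\lambda_2\to0$. By \eqref{e:lA} and \eqref{e:homothety},
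\[
\epsilon(g_i,J_i^I)^2\le C\ell_i\lambda_2^2/A_i.
\]
In the Heisenberg case the fiber has scalar curvature $-\frac12(k\ell_i/A_i)^2$, where $k\ne0$ is the Euler number. This is bounded by the Gauss equation, so $\ell_i\le CA_i$. In the abelian case the choice of the circle gives $\ell_i^2\le\lambda_1^2+\ell_i^2/4$, so $\ell_i\le2\lambda_1$. In both cases $\ell_i\to0$ and $\epsilon(g_i,J_i^I)^2\le C\lambda_2\to0$.

Finally, $K$ is a Killing field tangent to the fibers. So the normal derivative of $\log|K|$ is bounded by their second fundamental form, and $\ell_i\to0$ uniformly on $I$.
\end{proof}

\subsection{Construction of the cutting system}

Each fiber $F_i^{-1}(t)$ separates $X$ into two components, lying approximately over $[0,t]$ and $[t,1]$. Let $X_i(t)$ be the closure of the first, and put $k_i(t)=12-\chi(X_i(t))$.

\begin{proposition}\label{p:comparison}
Let $t_1<\dots<t_m$ be interior points of finitely many disjoint regular intervals $I$. Assume that for large $i$ the planes $J_i^I$ are all equal to one plane $J_i$, and put $\Delta_i=\Delta(g_i,J_i)$. Then for large $i$ we have $R_i^I=J_i$, and $F_i^{-1}(t_j)$ is a circle bundle with Euler number $\pm k_i(t_j)$. Moreover, there are normalized reduced configurations $\bz_i$ representing $p(g_i,J_i)$, and numbers $s_{i,j}\to s(t_j)$, such that
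\begin{align}
W_{\bz_i}(s_{i,j})&=(1+o(1))\frac{A_i(t_j)^2}{\Vol_i}=(1+o(1))\frac{\Vol_i}{4\Delta_i^2}\,\rho(t_j)^4,\label{e:values}\\
W_{\bz_i}'(s_{i,j})&=2k_i(t_j).\label{e:slopes}
\end{align}
\end{proposition}

\begin{proof}
We drop the index $i$. Rotate $\bom=(\omega_1,\omega_2,\omega_3)$ and $\bom^\dagger$ by the same element of $SO(3)$ so that $[\omega_1]\perp J$.

We first make the triple invariant. Let $\phi_u$, $0\le u\le1$, be the circle action, and put
\[
\bm\psi=\bom-\bom^\dagger,\qquad \bm\eta=\int_0^1(1-u)\,\phi_u^*(\iota_K\bm\psi)\,du.
\]
Then $d\bm\eta=\int_0^1\phi_u^*\bm\psi\,du-\bm\psi$. The action is isometric for $g^\dagger$ and $|K|\to0$, so both $\bm\eta$ and $d\bm\eta$ are $o(1)$. Fix a cutoff function $\varphi$, supported in the interiors of the intervals and equal to $1$ near the $t_j$. The closed triple
\[
\bom'=\bom+d\big(\varphi(F)\,\bm\eta\big)
\]
is cohomologous to $\bom$, is $o(1)$-close to it, and is invariant near the fibers $F^{-1}(t_j)$. It spans the self-dual forms of a conformal structure. In that structure $\omega_1'$ determines a compatible almost complex structure, and the $(2,0)$-part of $\omega_2'$ vanishes nowhere. This gives Definition \ref{d:cutting}(2) for $\omega_1'$.

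Next we find the hypersurfaces. Near $F^{-1}(t_j)$, the form $\iota_K\omega_1'$ descends to a closed $1$-form on the quotient by the circle. Its periods vanish because $[\omega_1]\perp R^I$, so it equals $d\mu$ for a moment map $\mu$. It differs by $o(|K|)$ from $\iota_K\omega_1^\dagger$, which has norm $(1+o(1))|K|$ and restricts to a constant form on each torus $T(t)$. An exact form has average zero on a flat torus, so this constant form is $o(|K|)$. Hence
\[
d\mu=|K|\,(\pm dF+o(1)).
\]
Let $N_j$ be the level set of $\mu$ through a point of $F^{-1}(t_j)$. Along the gradient lines of $F$, it is a graph over that fiber with height and slope $o(1)$. So $\omega_1'$ and the $N_j$ form a cutting system.

The planes in $TN_j$ orthogonal to $K$ are $o(1)$-close to complex lines for $\omega_1$. Therefore the reduced area of $D_j$ is $(1+o(1))A(t_j)$. Also $X_{<j}$ is diffeomorphic to $X(t_j)$, and
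\[
\int_{X_{<j}}(\omega_1')^2=2\Vol\cdot\,(s(t_j)+o(1)).
\]
Apply Proposition \ref{p:cut}, and divide the resulting configuration by $\sqrt{\Vol}$ to normalize it. This gives every assertion except the second equality in \eqref{e:values}. For that one, \eqref{e:homothety} and $R^I=J$ give
\begin{equation}\label{e:covolume}
\Delta=(1+o(1))\frac{\ell(t_j)^2A(t_j)}{2\Vol}.
\end{equation}
By \eqref{e:lA} we get $2\Delta A(t_j)=(1+o(1))\,\rho(t_j)^2\Vol$, as required.
\end{proof}

\section{Periods and limit measures}\label{s:proofs}

\subsection{Identification of the limit measure}

\begin{lemma}\label{l:unique}
Let $J_i$ and $J_i'$ be short sequences for $g_i$. If $p(g_i,J_i)$ stays in a compact subset of $\cP$, then $J_i=J_i'$ for large $i$.
\end{lemma}

\begin{proof}
The self-dual and anti-self-dual parts of an isotropic class have equal length. So $|e\cdot e'|\le2|e|_{g_i}|e'|_{g_i}$ for isotropic $e,e'$. Applying this to short bases shows that $J_i'\subset J_i^\perp$ for large $i$.

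Let $e$ be a vector of a short basis of $J_i'$, and let $\bar e$ be its image in $J_i^\perp/J_i$. If $u$ is a unit vector on the line defining $p(g_i,J_i)$, then
\[
2(\bar e\cdot u)^2-\bar e^{\,2}=2(\bar e\cdot u)^2\le2|e|_{g_i}^2\longrightarrow0.
\]
The form $2(x\cdot u)^2-x^2$ is positive definite. Its minimum on $\Lambda\setminus\{0\}$ is a positive continuous function on $\cP$. Hence $\bar e=0$ for large $i$, so $J_i'\subset J_i$. Both are primitive of rank two, so they are equal.
\end{proof}

\begin{proposition}\label{p:measure}
Let $g_i$ be as in Section \ref{s:regular}, and let $J_i$ be any short sequence.
\begin{enumerate}
\item If $p(g_i,J_i)\to\infty$, then $\rho\equiv1$.
\item If $p(g_i,J_i)\to p\in\cP$, then \eqref{e:criterion} holds for a normalized reduced configuration $\bz$ representing $p$, so the limit is $\bI_{V_p}$. For every interior point $t$ of a regular interval,
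\begin{equation}\label{e:scales}
\diam F_i^{-1}(t)\asymp\epsilon(g_i,J_i),\qquad \ell_i(t)\asymp\sqrt{\Vol_i}\asymp\Delta(g_i,J_i).
\end{equation}
If in addition $W_\bz$ is differentiable at $s(t)$, then $2k_i(t)=W_\bz'(s(t))$ for large $i$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $I$ be a regular interval. We have $p(g_i,J_i^I)\to\infty$, since otherwise Lemmas \ref{l:short} and \ref{l:unique} would give $J_i^I=J_i$ along a subsequence on which these points are bounded. Apply Proposition \ref{p:comparison} to two interior points $t,t'$ of $I$. By \eqref{e:values} and Lemma \ref{l:limits}(2), $\rho(t)=\rho(t')$. So $\rho$ is locally constant off a finite set. It is continuous, hence $\rho\equiv1$.

(2) Now Lemma \ref{l:unique} gives $J_i^I=J_i$ for every regular interval $I$ and large $i$. So Proposition \ref{p:comparison} applies to any finite set $\Sigma$ of regular points. Let $W(s)$ and $W^*(s)=W(1-s)$ be the two functions attached to $p$. By Lemma \ref{l:limits}(1), every subsequence of $W_{\bz_i}$ has a further subsequence converging to some $\widetilde W\in\{W,W^*\}$. By \eqref{e:values}, $\widetilde W\circ s$ is proportional to $\rho^4$ on $\Sigma$.

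Let $\Sigma$ run through an increasing sequence of sets with dense union. One of the two functions, say $W=W_\bz$, occurs infinitely often. By continuity it satisfies \eqref{e:criterion}.

Fix $t$. If $W^*\ne W$, then these functions are not proportional, since they have the same integral. We can then choose $\Sigma\ni t$ on which $W^*\circ s$ is not proportional to $\rho^4$. In either case $W_{\bz_i}\to W$ uniformly. Derivatives of concave functions converge at points where the limit is differentiable. So \eqref{e:slopes} gives the assertion about the integers $k_i(t)$.

Since $W(s(t))>0$, \eqref{e:values} gives $A_i(t)\asymp\sqrt{\Vol_i}$. Then \eqref{e:lA} and \eqref{e:covolume} give the second part of \eqref{e:scales}. Because $R_i^I=J_i$, \eqref{e:homothety} now shows that $\diam T_i(t)\asymp\epsilon(g_i,J_i)$. Finally $\ell_i(t)\asymp A_i(t)\le C(\diam T_i(t))^2$, so the fiber and its base have comparable diameters.
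\end{proof}

\subsection{A criterion for collapse to an interval}

So far the limit was assumed to be an interval. We remove this assumption by a connectedness argument. One could instead appeal to \cite{OT} at this point.

\begin{proposition}\label{p:interval}
If $J_i$ is short for $g_i$ and $p(g_i,J_i)$ stays in a compact subset of $\cP$, then $(X,g_i)$ converges to the unit interval. For every $p\in\cP$ there are such sequences with $p(g_i,J_i)\to p$.
\end{proposition}

\begin{proof}
Let $\Gr$ be the Grassmannian of positive $3$-planes in $H^2(X,\dR)$. Let $\Gr^\circ$ consist of the planes orthogonal to no integral class of square $-2$. Its complement is a locally finite union of submanifolds of codimension three. By Yau's theorem, the Torelli theorem and the surjectivity of the period map, each $\Pi\in\Gr^\circ$ is the period of a marked hyperk\"ahler K3 surface of unit diameter. Its isometry class $g_\Pi$ depends continuously on $\Pi$, and only on the orbit of $\Pi$ under the isometries of the lattice \cite{KT}.

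Fix an isotropic plane $J$ with a basis $e_1,e_2$. The K3 lattice is the orthogonal sum of two hyperbolic planes, containing $e_1$ and $e_2$ respectively, and a copy of $\Lambda$. So all isotropic planes with a basis and an isometry $J^\perp/J\cong\Lambda$ are equivalent.

Associate to $\Pi\in\Gr$ the positive definite form $|\cdot|_\Pi^2$ on $J_\dR$ and the point $p(\Pi)\in\dH^{17}$. The stabilizer of $J_\dR$ in $O(3,19)$ is a parabolic subgroup. It acts transitively on $\Gr$ and has Levi quotient $GL(2,\dR)\times O(1,17)$. Hence our map is a surjective fiber bundle, whose fibers are the orbits of the unipotent radical and are connected. As $\Gr^\circ$ is dense, this proves the last assertion. It also shows that for every open ball $B\subset\dH^{17}$ and every $\delta>0$ the set
\[
\mathcal U_\delta=\{\Pi\in\Gr^\circ:\ |e_1|_\Pi<\delta,\ |e_2|_\Pi<\delta,\ p(\Pi)\in B\}
\]
is connected. Taking Gromov-Hausdorff closures, put
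\[
\mathcal L=\bigcap_{\delta>0}\overline{\{g_\Pi:\Pi\in\mathcal U_\delta\}}.
\]
This is a nested intersection of compact connected sets, so it is connected. It suffices to show that $\mathcal L=\{[0,1]\}$ for all sufficiently large balls $B$.

First, $[0,1]\in\mathcal L$ when $B$ is large. To see this, take any of the families of \cite[Theorem 1.1]{HSVZ}. Near an endpoint it is modeled on a Gibbons-Hawking metric with potential proportional to $z$, so its limit density is proportional to $t^{1/3}$ there. This is not constant. By Lemma \ref{l:short} and Proposition \ref{p:measure}(1), a subsequence has short planes whose points $p$ converge in $\cP$.

It remains to show that $[0,1]$ is isolated in $\mathcal L$. Suppose that $Z_n\in\mathcal L\setminus\{[0,1]\}$ converge to $[0,1]$. By \cite[Theorem 1.1]{SZ}, each $Z_n$ is a hyperk\"ahler $4$-orbifold, a flat $\dT^3/\dZ_2$ or a topological $2$-sphere. In each case the complement of any point is path connected. Consequently there is $\eta_n\in(0,1)$ with the following property:
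\begin{quote}
In a closed Riemannian manifold within distance $\eta_n$ of $Z_n$, no set of diameter at most $\eta_n$ separates two points which are both at distance at least $1/4$ from it.
\end{quote}
Otherwise, in a limit, the separating sets would converge to a point $y\in Z_n$, and the two points to $x,x'\ne y$. A path from $x$ to $x'$ which avoids $y$ could then be approximated by broken geodesics which avoid the separating sets.

Choose $\Pi_n\in\mathcal U_{\eta_n/n}$ with $g_{\Pi_n}$ within distance $\eta_n/n$ of $Z_n$. Then $g_{\Pi_n}\to[0,1]$, and Proposition \ref{p:measure}(2) applies along a subsequence. By \eqref{e:scales}, the fiber over a regular point of $(1/3,2/3)$ has diameter at most $C\eta_n/n$. It separates points near the two ends of the interval. For large $n$ this contradicts the choice of $\eta_n$.
\end{proof}

\subsection{Completion of the main proofs}

\begin{proof}[Proof of Theorem \ref{t:periods}]
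In case (1), the metrics converge to the interval by Proposition \ref{p:interval}. Every subsequence has a further subsequence as in Section \ref{s:regular}, and its measured limit is $\bI_{V_p}$ by Proposition \ref{p:measure}(2). So the whole sequence converges to $\bI_{V_p}$.

In case (2), Lemma \ref{l:short} shows that every subsequence has a further subsequence along which $\inf_J\epsilon(g_i,J)\to0$. Hence this infimum tends to zero, and a short sequence exists. The last assertion follows in the same way from Proposition \ref{p:measure}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:classification}]
Given a sequence converging to a measured interval, choose short planes $J_i$. Along a subsequence, $p(g_i,J_i)$ converges in $\cP$ or tends to infinity. By Theorem \ref{t:periods}, the limit is $\bI_V$ with $V=V_p$ or $V$ constant, and both are admissible. Conversely, every admissible function is some $V_p$ by Lemma \ref{l:admissible}. It is realized by Proposition \ref{p:interval} and Theorem \ref{t:periods}(1).
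\end{proof}

\begin{proof}[Proof of Theorem \ref{t:walls}]
Pass to a subsequence as in Section \ref{s:regular}. Identify the limit with $\bI_V$ by Proposition \ref{p:measure}(2), and let $z(t)\in[a,b]$ correspond to $t\in[0,1]$. For all but finitely many $t$, we have $k_i(t)=V'(z(t))$ for large $i$.

Apply the Chern-Gauss-Bonnet formula to $X_i(t)$. The boundary term tends to zero, because the curvature and the second fundamental form are bounded along the fiber and its volume tends to zero. Hence
\[
\frac1{8\pi^2}\int_{X_i(t)}|\Rm_{g_i}|^2\dvol_{g_i}\longrightarrow12-V'(z(t)).
\]
The total mass is $24$, so \eqref{e:energy} follows. The limit has positive mass at each point of $\cS_V$, so the curvature blows up there. It has no mass elsewhere, so by \eqref{e:CT} we may take $\cS=\cS_V$. Part (1) now follows from Propositions \ref{p:comparison} and \ref{p:measure}(2). The final assertion follows from Lemma \ref{l:admissible} and Proposition \ref{p:interval}.
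\end{proof}

\begin{proof}[Proof of Corollary \ref{c:typeII}]
For a Type II degeneration, $J$ is an isotropic plane and is the weight one part of the monodromy filtration. The class $c_1(L_\tau)$ is monodromy invariant, so it is orthogonal to $J$. It is also a K\"ahler class of the Ricci-flat metric $g_\tau$, up to scale. Hence $p(g_\tau,J)=p$ for all $\tau$.

By Schmid's norm estimate \cite[Theorem 6.6]{Sch}, a class of weight one in $H^2$ has squared Hodge norm $O(1/|\log|\tau||)$. So $\epsilon(g_\tau,J)\to0$, and Theorem \ref{t:periods}(1) applies to every sequence $\tau_i\to0$.
\end{proof}

\end{document}
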